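\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm,enumerate,url}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}

\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\sC}{\mathsf C}
\newcommand{\bv}{\mathbf r}
\newcommand{\p}{{\bf p}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bin}{\operatorname{Bin}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{The hitting time for rigidity of random graphs in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

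\begin{abstract}
An $n$-vertex graph that is generically rigid in $\R^d$, where $d<n$, has minimum degree at least $d$ and at least $dn-\binom{d+1}2$ edges. For every $1\le d=d(n)<n$, we prove that with high probability the random graph process becomes rigid in $\R^d$ at the first step in which both conditions hold. This determines exactly the largest dimension in which $\cG(n,p)$ is rigid, for all $p$, and proves a conjecture of Krivelevich, Lew and Michaeli. The main tool is a regularity lemma for closed graphs in the rigidity matroid that is uniform in the dimension.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $G$ be a graph on the vertex set $[n]$, which we identify with its set of edges, and let $1\le d<n$. An embedding $\p:[n]\to\R^d$ is \emph{generic} if its $dn$ coordinates are algebraically independent over $\mathbb Q$. The graph $G$ is \emph{$d$-rigid} if every continuous motion of a generic embedding that keeps the edge lengths fixed keeps all pairwise distances fixed.

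Asimow and Roth~\cite{AR} expressed this property in terms of linear algebra. To a pair $uv$ assign the vector $\bv_{uv}\in(\R^d)^n$ that equals $\p(u)-\p(v)$ at $u$, equals $\p(v)-\p(u)$ at $v$, and vanishes elsewhere. The \emph{rigidity matrix} of $G$ has the rows $\bv_e$, $e\in G$. Its rank $\rk_d(G)$ is the same for all generic embeddings and is at most
\[
R_d:=dn-\binom{d+1}2,
\]
with equality if and only if $G$ is $d$-rigid. There are two elementary necessary conditions for $d$-rigidity: the minimum degree must satisfy $\delta(G)\ge d$, and the number of edges must satisfy $|G|\ge R_d$. For $d\ge3$, no combinatorial characterization of $d$-rigidity is known.

We study how far these conditions are from being sufficient in random graphs. Add the edges of $K_n$ one at a time in a uniformly random order, and let $G(n,M)$ be the graph formed by the first $M$ of them. Set
\begin{align*}
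M_{d\text{-rigid}}&:=\min\{M: G(n,M)\text{ is $d$-rigid}\},\\
M_d&:=\min\{M:\delta(G(n,M))\ge d\}.
\end{align*}
Thus $M_{d\text{-rigid}}\ge\max\{M_d,R_d\}$ always holds. As usual, $\cG(n,p)$ is the binomial random graph, and an event occurs a.a.s.\ if its probability tends to $1$ as $n\to\infty$.

Lew, Nevo, Peled and Raz~\cite{LNPR} proved that a.a.s.\ $M_{d\text{-rigid}}=M_d$ for every fixed $d$, following work on $d=1$ by Bollob\'as and Thomason~\cite{BT} and on $d=2$ by Jackson, Servatius and Servatius~\cite{JSS}. Krivelevich, Lew and Michaeli~\cite{KLM1} extended this to $d\le c\log n/\log\log n$. They conjectured~\cite[Conjecture 1.11]{KLM1} that in denser graphs the number of edges is asymptotically the only obstruction. Namely, if $p=\omega(\log n/n)$ and $\eps>0$ is fixed, then $\cG(n,p)$ should a.a.s.\ be $d$-rigid for
\begin{equation}\label{eq:KLM}
d<(1-\eps)\,n\bigl(1-\sqrt{1-p}\bigr).
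\end{equation}

Peled and Peleg~\cite{PP} asked for the largest dimension in which $\cG(n,p)$ is rigid. With $C_*=2/(1-\log2)$, they showed that it a.a.s.\ equals the minimum degree if $p<(1-\eps)C_*\log n/n$, and that it is $(1/2+o(1))np$ if $C_*\log n/n\le p=o(n^{-1/2})$. For larger $p$ the conjecture was known only up to a constant factor~\cite{KLM2}. For instance, Jord\'an, Liu and Vill\'anyi~\cite{JLV} proved that $\cG(n,1/2)$ is a.a.s.\ rigid in dimension $(7/32-o(1))n$, whereas \eqref{eq:KLM} predicts the constant $1-1/\sqrt2\approx0.293$. Exact results are also available at the far end of the range, for complements of graphs of maximum degree two~\cite{HMN}.

Our main result determines the hitting time in all dimensions, with no error term.

\begin{theorem}\label{thm:main}
For every sequence $1\le d=d(n)\le n-1$, a.a.s.
\[
M_{d\text{-}\mathrm{rigid}}=\max\left\{M_d,\ dn-\binom{d+1}2\right\}.
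\]
\end{theorem}

By the minimum degree estimates in~\cite{PP}, the two terms change places at $d\sim\log n/(1-\log 2)$. Above this point the theorem says that a random graph with exactly $R_d$ edges is a.a.s.\ $d$-rigid, so that not a single edge is wasted. The proof also answers the question of Peled and Peleg for all $p$.

\begin{corollary}\label{cor:gnp}
Let $G\sim\cG(n,p)$ for any $p=p(n)\in[0,1]$, or let $G=G(n,M)$ for any $M=M(n)$. Then a.a.s., for all $1\le d\le n-1$ simultaneously,
\[
G\text{ is $d$-rigid}\quad\Longleftrightarrow\quad \delta(G)\ge d\ \text{ and }\ |G|\ge dn-\binom{d+1}2 .
\]
\end{corollary}

This proves the conjecture of~\cite{KLM1}. Indeed, if $p=\omega(\log n/n)$, then a.a.s.\ $\delta(G)=(1+o(1))np$ and $|G|=(1+o(1))pn^2/2$, while \eqref{eq:KLM} implies $d<(1-\eps)np$ and $R_d\le(1-\eps^2)pn^2/2$.

The proof follows the plan of~\cite{LNPR}: find a large clique in the closure of the graph in the rigidity matroid, and then enlarge it using expansion. The difficulty lies in the first step. In~\cite{PP} the clique is obtained from a lemma of Vill\'anyi~\cite{Vil}, which requires $d=O(\sqrt n)$, and the edge count is only used up to a constant factor $1+\eps$. We instead differentiate an infinitesimal motion with respect to the embedding. This shows that in any closed graph, after deleting a few vertices, all circuits lie in a semi-algebraic subgraph whose complexity is bounded independently of $d$. It follows that the closure of $G(n,R_d)$ is either almost complete or adds very few edges, and a symmetry argument excludes the second possibility.

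\subsection*{Pseudorandom graphs}
Much of the argument is deterministic. An \emph{$(n,r,\lambda)$-graph} is an $r$-regular graph on $n$ vertices whose non-trivial adjacency eigenvalues have absolute value at most $\lambda$. Krivelevich, Lew and Michaeli~\cite{KLM3} showed that such a graph is $\lfloor 10^{-6}r\rfloor$-rigid if $\lambda/r$ is small enough, and asked whether $\lambda=o(r)$ implies rigidity in dimension $(1/2-o(1))r$. Since $R_d\le dn$, the next theorem gives a positive answer.

\begin{theorem}\label{thm:pseudo}
For every $\eps>0$ there is $\gamma>0$ such that for all $1\le d<n$, every $(n,r,\lambda)$-graph with $\lambda\le\gamma r$ and at least $(1+\eps)R_d$ edges is $d$-rigid.
\end{theorem}

\subsection*{Generic Global Rigidity}
A graph is \emph{globally $d$-rigid} if its edge lengths determine a generic embedding in $\R^d$ up to isometry. Let $M_{d\text{-GR}}$ be the hitting time of this property. For $n\ge d+2$, a globally $d$-rigid graph has minimum degree at least $d+1$ and more than $R_d$ edges, by Hendrickson~\cite{Hen}. Conversely, every $(d+1)$-rigid graph is globally $d$-rigid, by Jord\'an~\cite{Jor}. As in~\cite{LNPR}, we can therefore apply Theorem~\ref{thm:main} one dimension higher.

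\begin{corollary}\label{cor:global}
For every sequence $1\le d=d(n)\le n-2$, a.a.s.
\[
\max\{M_{d+1},R_d+1\}\le M_{d\text{-}\mathrm{GR}}\le\max\{M_{d+1},R_{d+1}\}.
\]
\end{corollary}

The two bounds coincide when $M_{d+1}\ge R_{d+1}$. In general they differ by less than $n$, so their ratio is a.a.s.\ $1+o(1)$, but we do not determine the exact hitting time.

Outline: Section~\ref{sec:proof} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:gnp} from three propositions. Section~\ref{sec:structure} contains the structural results on closed graphs. In Section~\ref{sec:clique} we use them to prove the first two propositions and Theorem~\ref{thm:pseudo}. The third proposition is proved in Section~\ref{sec:expansion}, and Section~\ref{sec:open} lists open problems.

\section{Proof of the main Theorem~\ref{thm:main}}\label{sec:proof}

Throughout, we write
\[
N=\binom n2,\qquad k=n-d-1,\qquad\text{so that}\qquad N-R_d=\binom{k+1}2 .
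\]
The \emph{closure} $\sC_d(G)$ consists of the pairs $uv$ for which $\bv_{uv}$ is spanned by $\{\bv_e:e\in G\}$. A graph is \emph{closed} if it equals its closure, and it is $d$-rigid if and only if its closure is $K_n$. Deleting columns of a matrix preserves the linear relations among its rows, so
\begin{equation}\label{eq:mono}
\sC_d(G)\supseteq \sC_{d'}(G)\qquad\text{whenever } d\le d'.
\end{equation}
A \emph{circuit} is a minimal set of edges whose rows are linearly dependent. For any $d$ neighbors $u$ of a vertex $v$, the vectors $\p(v)-\p(u)$ are linearly independent. Hence adding a new vertex of degree $j$ increases the rank by at least $\min\{j,d\}$, and every vertex of a circuit lies in at least $d+1$ of its edges.

Call $G$ \emph{$(d,\eta)$-expanding} if every vertex set $B$ with $1\le|B|\le\eta n$ contains a vertex that has at least $d$ neighbors outside $B$. The following is the bootstrap step of~\cite{LNPR}.

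\begin{observation}\label{obs:boot}
If $G$ is $(d,\eta)$-expanding and $\sC_d(G)$ contains a clique on at least $(1-\eta)n$ vertices, then $G$ is $d$-rigid.
\end{observation}

\begin{proof}
Let $A$ be a largest clique in $\sC_d(G)$. If $A\ne[n]$, then some $v\notin A$ has neighbors $u_1,\dots,u_d\in A$. For any other $x\in A$, all pairs in $\{u_1,\dots,u_d,v,x\}$ except possibly $vx$ are in $\sC_d(G)$. Since $K_{d+2}$ minus an edge is $d$-rigid, $vx\in\sC_d(G)$ as well. So $A\cup\{v\}$ is a larger clique, a contradiction.
\end{proof}

The first two propositions below concern the graph with exactly $R_d$ edges. The third supplies the expansion.

\begin{proposition}[Almost spanning clique]\label{prop:clique}
Fix $c,\eta>0$. If $d\to\infty$ and $k\ge cn$, then a.a.s.\ $\sC_d(G(n,R_d))$ contains a clique on at least $(1-\eta)n$ vertices.
\end{proposition}

\begin{proposition}[The highest dimensions]\label{prop:top}
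If $k=o(n)$, then a.a.s.\ $G(n,R_d)$ is $d$-rigid.
\end{proposition}

\begin{proposition}[Expansion]\label{prop:exp}
For every $c>0$ there is $\eta>0$ with the following property. If $1\le d_*=d_*(n)\le(1-c)n-1$, then a.a.s.\ the graph $G(n,\max\{M_d,R_{d_*}\})$ is $(d,\eta)$-expanding for every $1\le d\le d_*$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:gnp}]
We show that for every sequence $1\le d_*=d_*(n)\le n-1$, a.a.s.
\begin{equation}\label{eq:goal}
G(n,\max\{M_d,R_{d_*}\})\text{ is $d$-rigid for every }1\le d\le d_*.
\end{equation}
Passing to a subsequence, we may assume that $d_*/n$ converges. If the limit is $1$, then \eqref{eq:goal} follows from Proposition~\ref{prop:top} and \eqref{eq:mono}.

Otherwise let $d'=\max\{d_*,\lceil\sqrt{\log n}\,\rceil\}$. There is $c>0$ such that $n-d'-1\ge cn$ for large $n$. Take $\eta$ from Proposition~\ref{prop:exp}. By Proposition~\ref{prop:clique}, a.a.s.\ $\sC_{d'}(G(n,R_{d'}))$ has a clique on at least $(1-\eta)n$ vertices. Also, a.a.s.\ $M_1=(1/2+o(1))n\log n$ (see~\cite{Bol}), and so $R_{d'}\le\max\{M_1,R_{d_*}\}$. By \eqref{eq:mono}, for every $d\le d_*$ the same clique lies in $\sC_d(G(n,\max\{M_d,R_{d_*}\}))$. Proposition~\ref{prop:exp} and Observation~\ref{obs:boot} now give \eqref{eq:goal}.

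The case $d=d_*$ is Theorem~\ref{thm:main}. For the corollary in $G(n,M)$, we may assume $M\ge R_1$, and we let $d_*$ be the largest $d\le n-1$ with $R_d\le M$. If $d\le d_*$ and $\delta(G(n,M))\ge d$, then $M\ge\max\{M_d,R_{d_*}\}$, so \eqref{eq:goal} applies. Since the sequence $M(n)$ is arbitrary, the failure probability tends to $0$ uniformly in $M$. The statement for $\cG(n,p)$ follows by conditioning on the number of edges.
\end{proof}

\section{The structure of closed graphs}\label{sec:structure}

This section is deterministic. We work in homogeneous coordinates. Let $P$ be a real $n\times(d+1)$ matrix with algebraically independent entries, and write its rows as $p_v=t_v(\p(v),1)$. Then $\p$ is a generic embedding.

A \emph{stress} of a graph $F$ is a symmetric $n\times n$ matrix $\Omega$ such that $\Omega P=0$ and $\Omega_{uv}=0$ whenever $u\ne v$ and $uv\notin F$. The formulas
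\[
\Omega_{uv}=-\frac{\omega_{uv}}{t_ut_v},\qquad \Omega_{vv}=\frac1{t_v^2}\sum_{u:\,uv\in F}\omega_{uv}
\]
give a linear bijection between the relations $\sum_{uv\in F}\omega_{uv}\bv_{uv}=0$ and the stresses of $F$. In particular, the stresses form a space of dimension $|F|-\rk_d(F)$. We write $e_v$ for the standard basis vectors of $\R^n$, and $N[v]$ for the set consisting of $v$ and its neighbors in $F$.

At a generic embedding, every stress annihilates every infinitesimal motion. This fact belongs to the theory of stress kernels developed by Connelly~\cite{Con} and by Gortler, Healy and Thurston~\cite{GHT}; see also~\cite{Gar}. The next lemma takes one more derivative, in the spirit of the classical study of degenerate Gauss maps~\cite{GH}.

\begin{lemma}\label{lem:identities}
For every graph $F$ on $[n]$ there are vectors $q_v\in\R^{d+1}$, $v\in[n]$, and $n\times n$ matrices $D_{x,y}$, depending bilinearly on $x,y\in\R^{d+1}$, such that:
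\begin{enumerate}[\rm(i)]
\item $X_{uv}:=\ip{p_u}{q_v}+\ip{q_u}{p_v}\ne0$ for every pair $uv\notin\sC_d(F)$.
\end{enumerate}
Moreover, for every stress $\Omega$ of $F$, every vertex $v$ and all $x,y$:
\begin{enumerate}[\rm(i)]
\setcounter{enumi}{1}
\item $\Omega D_{x,y}+D_{y,x}^T\Omega=0$.
\item If $\Omega\xi$ is supported on $N[v]$, then $\xi^T\Omega\,(D_{p_v,y}+\ip{y}{q_v}I)=0$.
\item $\Omega D_{y,p_v}e_v=\ip{y}{q_v}\,\Omega e_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
For an unknown $n\times(d+1)$ matrix $Q$ put $X=PQ^T+QP^T$, and consider the linear system
\begin{equation}\label{eq:flex}
X_{ij}=0\qquad\text{whenever } ij\in F\text{ or } i=j.
\end{equation}
For symmetric $\Omega$ we have $\sum_{i,j}\Omega_{ij}X_{ij}=2\tr(Q^T\Omega P)$. So if $uv\notin F$ and the linear form $X_{uv}$ is a combination of the forms in \eqref{eq:flex}, then $F\cup\{uv\}$ has a stress that is nonzero at $uv$, and $uv\in\sC_d(F)$. The system is defined over the infinite field $\mathbb Q(P)$ generated by the entries of $P$. Hence it has a single solution $Q$ over this field with $X_{uv}\neq0$ for all $uv\notin\sC_d(F)$. Its rows $q_v$ satisfy (i).

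By algebraic independence, $Q$ is the value at $Z=P$ of a matrix $Q(Z)$ of rational functions, defined near $P$, such that
\[
X(Z):=ZQ(Z)^T+Q(Z)Z^T
\]
vanishes identically on $F$ and on the diagonal. Let $Q'(Y)$ be the derivative of $Q(Z)$ at $P$ in the direction $Y$, and define
\[
D_{x,y}\,\zeta:=Q'(\zeta y^T)\,x\qquad(\zeta\in\R^n).
\]

Let $\Omega$ be a stress of $F$ (at the fixed point $P$). For every $Y$ and all small $t$,
\[
0=\tr\bigl(\Omega X(P+tY)\bigr)=2t\,\tr\bigl(Y^T\Omega\, Q(P+tY)\bigr).
\]
The coefficient of $t$ shows that $\Omega Q=0$. The coefficient of $t^2$ shows that $\tr(Y^T\Omega Q'(Y))=0$ for all $Y$. Polarizing this identity at $\xi x^T$ and $\zeta y^T$ gives
\[
\xi^T\Omega D_{x,y}\zeta+\zeta^T\Omega D_{y,x}\xi=0,
\]
which is (ii).

Now suppose that $w=\Omega\xi$ is supported on $N[v]$. The $v$-th column of $X(Z)$ vanishes on $N[v]$, so $w^TX(Z)e_v=0$ identically. Differentiating at $P$, and using $w^TP=w^TQ=0$, we get
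\[
w^TYq_v+w^TQ'(Y)p_v=0 .
\]
Taking $Y=\zeta y^T$ gives (iii). Finally, $\Omega e_v$ is supported on $N[v]$, so (ii) and (iii) give $\Omega D_{y,p_v}e_v=-D_{p_v,y}^T\Omega e_v=\ip y{q_v}\Omega e_v$.
\end{proof}

Our first application handles graphs that are close to complete.

\begin{lemma}\label{lem:dense}
Let $F$ be an $n$-vertex graph that is not $d$-rigid, in which every vertex is non-adjacent to at most $\Delta$ other vertices. Then $|F|<R_d+2\Delta k$.
\end{lemma}

\begin{proof}
Pick $uv\notin\sC_d(F)$ and a stress $\Omega$. The vectors $\xi$ for which $\Omega\xi$ is supported on $N[v]$ form a subspace of codimension at most $\Delta$, and similarly for $u$. By Lemma~\ref{lem:identities}(iii), each of the matrices
\[
\Omega\,(D_{p_v,p_u}+\ip{p_u}{q_v}I)\qquad\text{and}\qquad\Omega\,(D_{p_u,p_v}+\ip{p_v}{q_u}I)
\]
has rank at most $\Delta$. By (ii), the sum of the first and the transpose of the second is $X_{uv}\Omega$. By (i), it follows that every stress has rank at most $2\Delta$.

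View the stresses as quadratic forms on the quotient of $\R^n$ by the column space of $P$, which has dimension $k$. Let $\Omega_0$ be a stress of maximal rank $\rho\le2\Delta$. Every stress $\Omega$ vanishes on $\ker\Omega_0$ as a quadratic form, since otherwise $\Omega_0+t\Omega$ would have rank larger than $\rho$ for small $t\ne0$. Therefore
\[
|F|-R_d<|F|-\rk_d(F)\le\binom{k+1}2-\binom{k-\rho+1}2\le\rho k\le 2\Delta k.\qedhere
\]
\end{proof}

For the second application we need the regularity lemma for semi-algebraic graphs of Fox, Gromov, Lafforgue, Naor and Pach~\cite{FGLNP}; see Fox, Pach and Suk~\cite{FPS} for a quantitative version. Two disjoint vertex sets form a \emph{homogeneous} pair if the bipartite graph between them is complete or empty. We use the following form, in which pairs inside a part count as exceptional. This costs nothing, since the parts can be subdivided.

\begin{theorem}[\cite{FGLNP,FPS}]\label{thm:FPS}
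For every semi-algebraic set $\Sigma\subseteq\R^m\times\R^m$ and every $\eps>0$ there is $T$ with the following property. Let $H$ be a graph on a finite set $V\subset\R^m$ in which distinct points $a,b$ are adjacent if and only if $(a,b)\in\Sigma$. Then $V$ has a partition into at most $T$ parts such that all but at most $\eps|V|^2$ pairs of vertices lie between two parts that form a homogeneous pair.
\end{theorem}

\begin{lemma}[Regularity of closed graphs]\label{lem:regular}
For every $\eps>0$ there is $T=T(\eps)$ such that the following holds for all $1\le d<n$. For every graph $F=\sC_d(F)$ on $[n]$, the edges of $K_n$ can be partitioned into three graphs $F_0,F_1,F_2$ such that
\begin{enumerate}[\rm(a)]
\item $|F_0|\le\eps n^2$,
\item $F_2$ is an edge-disjoint union of at most $T$ complete bipartite graphs, and
\item $F_1\subseteq F$ and $\rk_d(F)\ge\rk_d(F_1)+|F\cap F_2|$.
\end{enumerate}
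\end{lemma}

\begin{proof}
Let $J=\lceil2/\eps\rceil$. For $U\subseteq[n]$, regard $F[U]$ as a graph on $[n]$ in which the vertices outside $U$ are isolated. Let $W(U)\subseteq\R^n$ be the intersection of the kernels of all stresses of $F[U]$. For $v\in U$, the space $W(U\setminus\{v\})$ contains both $W(U)$ and $e_v$.

\smallskip
\emph{Step 1: deleting vertices.} Start with $U=[n]$. As long as some $v\in U$ satisfies $\dim W(U\setminus\{v\})>\dim W(U)+J$, delete it from $U$. At most $n/J$ vertices are deleted. For the final set $U$, the spaces
\[
E_v:=W(U\setminus\{v\})/W(U),\qquad v\in U,
\]
have dimension at most $J$.

Apply Lemma~\ref{lem:identities} to $F':=F[U]$. By (ii), the kernel of each stress of $F'$ is invariant under all the matrices $D_{x,y}$. Since the stresses of $F[U\setminus\{v\}]$ are stresses of $F'$, these matrices act on every $E_v$. Choose a basis of $E_v$. Let $A_v(x,y)$ be the matrix of the action of $D_{x,y}$, and let $a_v$ be the coordinate vector of the class of $e_v$. Pad them with zeros to obtain a $J\times J$ matrix and a vector in $\R^J$. By (iv),
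\begin{equation}\label{eq:eigen}
A_v(y,p_v)\,a_v=\ip y{q_v}\,a_v\qquad\text{for all }y.
\end{equation}

\smallskip
\emph{Step 2: an auxiliary graph.} Define a graph $H$ on $U$ by joining distinct $u,v$ if there is a $J\times J$ matrix $B$ such that $a_u^TBa_v\ne0$ and
\begin{equation}\label{eq:invariant}
A_u(x,y)^TB+BA_v(y,x)=0\qquad\text{for all }x,y\in\R^{d+1}.
\end{equation}
Transposing $B$ shows that this relation is symmetric. The graph $H$ has two properties.

First, $H$ contains every edge $uv$ at which some stress $\Omega$ of $F'$ is nonzero. Indeed, $\Omega$ induces a bilinear form on $E_u\times E_v$. Its matrix $B$, padded with zeros, satisfies \eqref{eq:invariant} by (ii), and $a_u^TBa_v=\Omega_{uv}$.

Second, $H\subseteq F'$. Indeed, given $uv\in H$, take $x=p_v$ and $y=p_u$ in \eqref{eq:invariant}, and multiply by $a_u^T$ on the left and by $a_v$ on the right. By \eqref{eq:eigen} we obtain $X_{uv}\cdot a_u^TBa_v=0$. Thus $X_{uv}=0$, and (i) gives $uv\in\sC_d(F')\subseteq F$.

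\smallskip
\emph{Step 3: the complexity of $H$ is bounded.} We claim that there are $J^2$ pairs $(x_i,y_i)$ such that, for all $u,v\in U$, imposing the equation in \eqref{eq:invariant} at these pairs alone gives the same space of solutions $B$. Choose the pairs one at a time. For each ordered pair $(u,v)$ whose current solution space is still too large, fix a current solution $B$ that violates \eqref{eq:invariant}. The $(x,y)$ at which this $B$ satisfies the equation form a proper algebraic subset of $\R^{2d+2}$. Choose the next pair outside these finitely many subsets. Every solution space that was too large then drops in dimension, so $J^2$ steps suffice.

Represent $v\in U$ by the point of $\R^{2J^4+J+1}$ that lists $v$, $a_v$ and the matrices $A_v(x_i,y_i)$ and $A_v(y_i,x_i)$. Adjacency in $H$ is now expressed by an existential formula in the coordinates of the two points, and this formula depends only on $J$. By the Tarski--Seidenberg theorem it defines a semi-algebraic set $\Sigma$ that depends only on $J$.

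\smallskip
\emph{Step 4: the partition.} Apply Theorem~\ref{thm:FPS} to $H$ with $\eps/2$. Let $F_1$ consist of the vertex pairs lying between two parts that are complete to each other in $H$. Let $F_2$ consist of those lying between two parts with no edge of $H$ between them, and let $F_0$ consist of all remaining pairs in $[n]$. Then $|F_0|\le n^2/J+\eps n^2/2\le\eps n^2$, and (b) holds. By Step~2, $F_1\subseteq F'$, and the edges of $F\cap F_2\subseteq F'$ take part in no linear relation among the rows of $F'$. Hence $\rk_d(F)\ge\rk_d(F')\ge\rk_d(F_1)+|F\cap F_2|$.
\end{proof}

\section{Proofs of Propositions~\ref{prop:clique} and~\ref{prop:top}}\label{sec:clique}

In this section we abbreviate $R=R_d$. We begin by showing that a graph of intermediate density has more than its proportional share of the rank. The random ordering in the proof is borrowed from Vill\'anyi~\cite{Vil}; see also~\cite{JLV}.

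\begin{lemma}\label{lem:rank}
Every $n$-vertex graph $F$ with $aN$ edges satisfies
\[
\rk_d(F)\ge\Bigl(a+\frac{k^2}{9n^2}\min\{a,1-a\}\Bigr)R .
\]
\end{lemma}

\begin{proof}
Insert the vertices in a uniformly random order. The number of earlier neighbors of $v$ is uniform in $\{0,\dots,\deg v\}$, and a vertex with $j$ earlier neighbors adds at least $\min\{j,d\}$ to the rank. Taking expectations, $\rk_d(F)\ge\sum_v\varphi(\deg v)$, where
\[
\varphi(t)=\begin{cases}t/2,&0\le t\le d,\\[2pt] d-\dfrac{d(d+1)}{2(t+1)},&t\ge d.\end{cases}
\]
The function $\varphi$ is concave and $\varphi(n-1)=R/n$. So $g(s):=\varphi(s(n-1))/\varphi(n-1)$ is concave on $[0,1]$, with $g(0)=0$ and $g(1)=1$.

If $(n-1)/2\le d$, then $g(1/2)=N/(2R)\ge\frac12+\frac{N-R}{2N}\ge\frac12+\frac{k^2}{2n^2}$. Otherwise $z:=(d+1)/(n+1)\le1/2$ and $g(1/2)\ge(1-z)/(1-z/2)\ge2/3$. In both cases $g(1/2)\ge\frac12+\frac{k^2}{6n^2}$, and concavity gives $g(s)\ge s+\frac{k^2}{3n^2}\min\{s,1-s\}$. Therefore
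\[
\rk_d(F)\ge\Bigl(a+\frac{k^2}{3n^2}\cdot\frac S{2N}\Bigr)R,\qquad\text{where } S=\sum_v\min\{\deg v,\ n-1-\deg v\}.
\]

Let $A$ be the set of vertices of degree at least $(n-1)/2$, and let $B$ be its complement. Then $S$ equals $|A||B|$, plus twice the number of non-edges in $A$, plus twice the number of edges in $B$. If $|A|\ge|B|$, then $\binom{|B|}2\le|A||B|/2$, so $F$ has at most $3S/2$ non-edges. Symmetrically, if $|B|\ge|A|$, then $F$ has at most $3S/2$ edges. Thus $S\ge\frac23\min\{a,1-a\}N$, and the lemma follows.
\end{proof}

Call a graph with $M$ edges \emph{$\gamma$-uniform} if any two disjoint vertex sets $A,B$ are joined by at least $(M/N)|A||B|-\gamma M$ edges.

\begin{lemma}[Dichotomy]\label{lem:dichotomy}
For all $0<c,\beta\le1$ there is $\gamma>0$ such that the following holds whenever $k\ge cn$ and $G$ is a $\gamma$-uniform graph with $M\ge R$ edges. Either
\[
|\sC_d(G)|\ge N-\beta n^2\qquad\text{or}\qquad|\sC_d(G)|\le R+\beta n^2 .
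\]
If $M\ge(1+c)R$, then the first alternative holds.
\end{lemma}

\begin{proof}
Let $\eps=\beta c^2/46$ and $\gamma=\eps/T(\eps)$. Apply Lemma~\ref{lem:regular} to $F=\sC_d(G)$, and write $|F_1|=aN$. If $1-a\le45\eps/c^2$, then the first alternative holds, because $F_1\subseteq F$. So assume $1-a>45\eps/c^2$.

Since $|F_0|\le\eps n^2\le4\eps N$, uniformity and (b) give
\[
|F\cap F_2|\ge|G\cap F_2|\ge M\bigl(|F_2|/N-\eps\bigr)\ge M(1-a-5\eps)>0 .
\]
By (c) and Lemma~\ref{lem:rank},
\begin{equation}\label{eq:balance}
R\ge\rk_d(F)\ge\Bigl(a+\frac{c^2}9\min\{a,1-a\}\Bigr)R+M(1-a-5\eps).
\end{equation}
As $M\ge R$, this forces $\min\{a,1-a\}\le45\eps/c^2$, and hence $a\le45\eps/c^2$. By (c) we also have $|F\cap F_2|\le R$. Therefore $|F|\le|F_0|+|F_1|+R\le R+\beta n^2$.

If $M\ge(1+c)R$, then \eqref{eq:balance} gives $1-a\ge(1+c)(1-a-5\eps)$. Thus $1-a\le10\eps/c$, contrary to our assumption.
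\end{proof}

The first alternative produces the clique we are looking for.

\begin{lemma}\label{lem:clique}
Let $c>0$, $k\ge cn$ and $0<\eta\le c/2$. Every closed graph $F$ with at least $N-c\eta n^2/32$ edges contains a clique on at least $(1-\eta)n$ vertices.
\end{lemma}

\begin{proof}
Let $A$ be the set of vertices with at most $\Delta:=cn/16$ non-neighbors. Counting non-edges gives $|A|\ge(1-\eta)n$, so $k':=|A|-d-1\ge cn/2$. The graph $F[A]$ is closed. If it is not complete, then it is not $d$-rigid, and by Lemma~\ref{lem:dense} it has more than
\[
\binom{k'+1}2-2\Delta k'\ge k'\Bigl(\frac{k'}2-2\Delta\Bigr)\ge\frac{c^2n^2}{16}
\]
non-edges. This exceeds $c\eta n^2/32$, a contradiction.
\end{proof}

The second alternative is excluded by looking at the last edge of the process. The argument is analogous to the use of the minimum distance of a code to pass from bit errors to block errors on the erasure channel (see, e.g.,~\cite{RM}).

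\begin{lemma}\label{lem:last}
Let $d=d(n)\ge3$, $L=L(n)\ge0$ and $G=G(n,R)$. Then
\[
\PP\bigl(G\text{ is not $d$-rigid and }|\sC_d(G)|\le R+L\bigr)\le\frac{200(L+1)}{\binom{k+1}2+1}+o(1).
\]
\end{lemma}

\begin{proof}
We first show that a.a.s.\ every circuit in $G$ has at least $R/200$ edges. A circuit on $t$ vertices has at least $j:=\lceil t(d+1)/2\rceil\ge2t$ edges. Any $j$ given pairs belong to $G$ with probability at most $(R/N)^j$, and $R/N\le2d/(n-1)$. So for $t\le n/100$, the expected number of $t$-sets spanning at least $j$ edges is at most
\[
\binom nt\Bigl(\frac{e\binom t2R}{jN}\Bigr)^j\le\Bigl(\frac{en}t\Bigr)^t\Bigl(\frac{2et}n\Bigr)^{2t}=\Bigl(\frac{4e^3t}n\Bigr)^t .
\]
Since $4e^3<100$, the sum over these $t$ is $o(1)$. Hence a.a.s.\ every circuit has more than $n/100$ vertices, and thus at least $n(d+1)/200\ge R/200$ edges.

Let $\mathcal E$ be the event that $G$ is not $d$-rigid, $|\sC_d(G)|\le R+L$, and all circuits in $G$ have at least $R/200$ edges. Let $f$ be the last edge added, and let $G^-=G(n,R-1)$. Let $\mathcal F$ be the event that $f\in\sC_d(G^-)$ and $|\sC_d(G^-)|\le R+L$.

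On $\mathcal E$ we have $\rk_d(G)<R=|G|$, so $G$ contains a circuit. Given $G$, the edge $f$ is uniform in $G$, so it lies in this circuit with probability at least $1/200$. In that case $\sC_d(G^-)=\sC_d(G)$ and $\mathcal F$ occurs. Thus $\PP(\mathcal F)\ge\PP(\mathcal E)/200$.

On the other hand, given $G^-$, the edge $f$ is uniform among its $N-R+1$ non-edges. If $|\sC_d(G^-)|\le R+L$, then at most $L+1$ of them lie in $\sC_d(G^-)$. Hence $\PP(\mathcal F)\le(L+1)/(N-R+1)$, which proves the lemma.
\end{proof}

Below we use the fact that the Chernoff--Hoeffding bounds for binomial variables also hold for hypergeometric ones~\cite[Section 2.1]{JLR}.

\begin{proof}[Proof of Proposition~\ref{prop:clique}]
We may assume $c\le1$ and $\eta\le c/2$. Fix $0<\beta\le c\eta/32$ and take $\gamma$ from Lemma~\ref{lem:dichotomy}. A given pair of sets violates $\gamma$-uniformity in $G=G(n,R)$ with probability at most $\exp(-2\gamma^2R)$. There are at most $4^n$ such pairs and $R/n\ge d/2\to\infty$, so $G$ is a.a.s.\ $\gamma$-uniform.

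By Lemmas~\ref{lem:dichotomy} and~\ref{lem:clique}, a.a.s.\ either $\sC_d(G)$ has the required clique, or $G$ is not $d$-rigid and $|\sC_d(G)|\le R+\beta n^2$. By Lemma~\ref{lem:last}, the latter has probability at most $400\beta/c^2+o(1)$. Since $\beta$ can be taken arbitrarily small, the proposition follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:top}]
The complement $\overline G$ of $G=G(n,R)$ is a uniformly random graph with $\binom{k+1}2$ edges. The case $k=0$ is trivial, and we split the remaining values into two ranges.

Suppose that $k\ge n^{1/5}$. Each degree in $\overline G$ has mean $k(k+1)/n$, so a.a.s.\ all of them are at most $\Delta:=7k(k+1)/n+2\log n=o(k)$. If this holds and $G$ is not $d$-rigid, then Lemma~\ref{lem:dense}, applied to $\sC_d(G)$, gives $|\sC_d(G)|\le R+2\Delta k$. By Lemma~\ref{lem:last} this happens with probability $O(\Delta/k)+o(1)=o(1)$.

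Suppose that $1\le k<n^{1/5}$. The expected number of pairs of adjacent edges in $\overline G$ is $O(k^4/n)$, so $\overline G$ is a.a.s.\ a matching. Complements of matchings are covered by~\cite{HMN}, but there is also a short direct argument. Label the edges of the matching $u_{ij}v_{ij}$, for $1\le i\le j\le k$. Let $\Gamma$ be an $n\times k$ matrix whose rows $u_{ij}$ and $v_{ij}$ are the $i$-th and $j$-th standard basis vectors, respectively. It has rank $k$. Let the $d+1$ columns of $P_0$ be a basis of $\ker\Gamma^T$.

A symmetric matrix $\Omega$ with $\Omega P_0=0$ has the form $\Gamma S\Gamma^T$ with $S$ symmetric, and its entry at $u_{ij}v_{ij}$ is $S_{ij}$. Hence the map $\Omega\mapsto\Omega P_0$ is injective on the symmetric matrices that vanish on $\overline G$. The same then holds with the generic matrix $P$ in place of $P_0$. So $G$ has no nonzero stress, and $\rk_d(G)=|G|=R$.
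\end{proof}

The same lemmas apply to pseudorandom graphs.

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
Assume $\eps\le1$, and put $c=\eps/3$, $\eta=c/2$ and $\beta=c\eta/32$. Let $G$ be the graph, with $M=nr/2$ edges. From $N\ge(1+\eps)R$ we get $k^2\ge\binom{k+1}2\ge\eps N/2\ge\eps n^2/8$, so $k\ge cn$. Also $r\ge(1+\eps)2R/n\ge(1+\eps)d$.

The expander mixing lemma~\cite{AC} states that the number $e(A,B)$ of ordered adjacent pairs in $A\times B$ satisfies
\[
\bigl|e(A,B)-r|A||B|/n\bigr|\le\lambda\sqrt{|A||B|}.
\]
So $G$ is $(\gamma+1/n)$-uniform. Moreover $1/n\le\gamma$, since a graph with an edge has $\lambda\ge1$. For small $\gamma$, Lemmas~\ref{lem:dichotomy} and~\ref{lem:clique} therefore give a clique on at least $(1-\eta)n$ vertices in $\sC_d(G)$.

If $|B|\le\eta n$ and $\gamma\le\eps/4$, then the number of edges leaving $B$ is
\[
r|B|-e(B,B)\ge(1-\eta-\gamma)r|B|\ge d|B|.
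\]
So $G$ is $(d,\eta)$-expanding, and Observation~\ref{obs:boot} completes the proof.
\end{proof}

\section{Proof of Proposition~\ref{prop:exp}}\label{sec:expansion}

Assume $c\le1$ and let $C=24/c^2$. Note that being $(d,\eta)$-expanding is preserved by adding edges and by decreasing $d$. We consider two cases.

\smallskip
\emph{Case 1: $d_*\ge C\log n$.} It suffices to show that $G(n,R_{d_*})$ is a.a.s.\ $(d_*,c/4)$-expanding. Its average degree is $d_*(2n-d_*-1)/n\ge(1+c)d_*$. For a set $B$ of size $b\le cn/4$, the number of edges leaving $B$ is therefore hypergeometric with mean
\[
\mu\ge(1+c)(1-c/4)\,bd_*\ge(1+c/2)\,bd_* .
\]
It is smaller than $bd_*$ with probability at most
\[
\exp\bigl(-(\mu-bd_*)^2/(2\mu)\bigr)\le\exp(-c^2bd_*/12)\le n^{-2b}.
\]
A union bound over $B$ settles this case.

\smallskip
\emph{Case 2: $d_*<C\log n$.} We show that a.a.s.\ $G(n,M_d)$ is $(d,\eta)$-expanding for all $d\le d_*$, by adapting the arguments of~\cite{LNPR,PP}. Choose $C'=C'(c)\ge 1$ so that $p_+:=C'\log n/n$ satisfies $\PP(\bin(n-1,p_+)<C\log n)\le n^{-2}$ for large $n$. Let $\eta=\min\{c/4,1/(20C')\}$. For each $d\le d_*$ define $p_d\le p_+$ by
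\[
\PP(\bin(n-1,p_d)<d)=n^{-0.9}.
\]
Generate the process by ordering independent uniform labels in $[0,1]$ on the edges of $K_n$. Let $G_d$ and $G_+$ consist of the edges with labels below $p_d$ and $p_+$, respectively.

A.a.s.\ $\delta(G_+)\ge d_*$. The number of vertices of degree less than $d$ in $G_d$ has mean $n^{0.1}$. Two given vertices both have degree less than $d$ with probability at most
\[
\PP(\bin(n-2,p_d)<d)^2\le n^{-1.8}(1-p_+)^{-2}.
\]
By Chebyshev's inequality, $\PP(\delta(G_d)\ge d)=O(n^{-0.1})$. Since $d_*=O(\log n)$, a.a.s.
\begin{equation}\label{eq:sandwich}
G_d\subseteq G(n,M_d)\subseteq G_+\qquad\text{for all }d\le d_* .
\end{equation}

Assume \eqref{eq:sandwich}, and suppose that a set $B$ of size $1\le b\le\eta n$ violates the expansion of $G(n,M_d)$. Then every vertex of $B$ has fewer than $d$ neighbors outside $B$ in $G_d$. Since $\delta(G(n,M_d))\ge d$, every vertex of $B$ also has a neighbor inside $B$, so $B$ spans at least $b/2$ edges in $G_+$. For fixed $B$ and $d$, these $b+1$ events depend on disjoint sets of labels. Their probabilities are bounded by
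\begin{align*}
\PP(\bin(n-b,p_d)<d)&\le n^{-0.9}(1-p_d)^{-(b-1)}\le n^{-0.9}e^{2bp_+}\le n^{-0.8},\\
\PP\bigl(\bin\bigl(\tbinom b2,p_+\bigr)\ge b/2\bigr)&\le(ebp_+)^{b/2}.
\end{align*}
So the expected number of pairs $(B,d)$ for which all of them occur is at most
\[
d_*\sum_{1\le b\le\eta n}\Bigl(\frac{en}b\cdot n^{-0.8}\cdot\sqrt{ebp_+}\Bigr)^b\le d_*\sum_{b\ge1}\bigl(e^{3/2}n^{0.2}\sqrt{p_+}\bigr)^b=n^{-0.3+o(1)},
\]
which completes the proof. \qed

\section{Open Problems}\label{sec:open}

Corollary~\ref{cor:global} leaves a gap of at most $n-d-2$ steps in the hitting time for global rigidity. We expect the lower bound to be the truth.

\begin{conj}
For every sequence $1\le d=d(n)\le n-2$, a.a.s.\ $M_{d\text{-}\mathrm{GR}}=\max\{M_{d+1},R_d+1\}$.
\end{conj}

For large $d$ this would imply that $G(n,R_d+1)$ is a.a.s.\ a circuit, whereas Theorem~\ref{thm:main} shows only that its unique circuit contains all but an $o(1)$ fraction of its edges.

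Theorem~\ref{thm:main} treats one dimension along the whole process, and Corollary~\ref{cor:gnp} treats all dimensions at one time. Does $M_{d\text{-rigid}}=\max\{M_d,R_d\}$ a.a.s.\ hold for all $d$ simultaneously? The error probability that we obtain from Lemma~\ref{lem:last} is too large for a union bound over $d$.

Finally, Lemma~\ref{lem:dichotomy} needs uniformity at a scale that graphs of bounded degree do not have. Our method therefore leaves open the conjecture of~\cite{LNPR} on the giant rigid component of $\cG(n,c/n)$, and the conjecture of~\cite{KLM1} that a random $2d$-regular graph is a.a.s.\ $d$-rigid for fixed $d\ge 2$. Asymptotic versions of both were proved by Peled~\cite{Pel}.

\end{document}
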